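\documentclass[12pt,oneside]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\C{\mathbb C}\def\E{\mathbb E}
\def\cN{\mathcal N}\def\cF{\mathcal F}\def\one{\mathbf 1}
\def\om{\omega}\def\eps{\varepsilon}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{Minami estimates for singular random potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An inequality of Minami bounds the probability that the Anderson model in a box
$\Omega\subset\Z^d$ has two eigenvalues in an interval $I$ by $C(|I||\Omega|)^2$,
provided the single-site law has a bounded density. For laws that are only
$\alpha$-H\"older continuous, the known general bound has $|I|^{2\alpha}$ in place
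of $|I|^2$. We prove the inequality with the full power $|I|^2$, together with its
analogue for any number of eigenvalues, for every compactly supported H\"older law,
in all dimensions and at all energies and disorders. For $d\ge2$ the H\"older
condition is also necessary. The proof gives a local spectral averaging theorem,
which also extends the Simon--Wolff criterion for point spectrum to these laws.
\end{abstract}

\section{Introduction}

A well-known estimate of Minami \cite{Mi} says that the eigenvalues of the Anderson
model rarely come in close pairs. Let $\Omega\subset\Z^d$, $d\ge1$, be a \emph{box},
i.e., a product of intervals of integers, and let
$$(Hu)(x)=\sum_{y\in\Omega,\ y\sim x}u(y)+\om_xu(x),\qquad u\in\ell^2(\Omega),$$
where the $\om_x$ are independent real random variables. For finite $\Omega$, write
$\cN(I)$ for the number of eigenvalues of $H$ in an interval $I$. If the $\om_x$ have
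a common bounded density, then $\E\,\cN(I)\le C|I||\Omega|$ by Wegner \cite{We}, and
Minami showed that
\begin{equation}\label{minami}
\E\big[\cN(I)(\cN(I)-1)\big]\le C\big(|I||\Omega|\big)^2 .
\end{equation}
This is the main probabilistic input in proofs of Poisson statistics \cite{Mi,GK} and
of simplicity of eigenvalues \cite{KM} in the localized regime. Graf and Vaghi
\cite{GV} and Bellissard, Hislop and Stolz \cite{BHS} extended it to higher factorial
moments. Our aim is to decide whether \eqref{minami} survives when the single-site law
is singular, for instance when it is the Cantor measure.

\medskip
We assume that, for some $M,C_0$ and $0<\alpha\le1$, the law $\mu_x$ of each $\om_x$
satisfies
\begin{equation}\label{holder}
\operatorname{supp}\mu_x\subset[-M,M],\qquad
\mu_x(I)\le C_0|I|^\alpha\ \text{ for all intervals } I .
\end{equation}
The closest earlier result is that of Combes, Germinet and Klein \cite{CGK}, who bound
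the $n$-th factorial moment of $\cN(I)$ by $C(|I|^\alpha|\Omega|)^n$. For $\alpha<1$
this gives no information at the scale $|I|\approx|\Omega|^{-1}$ of the mean level
spacing. On the line, Klopp \cite{Kl} deduced weaker Minami estimates from Wegner
estimates and localization, and Bourgain \cite{Bo2} obtained Minami-type bounds for
singular laws using transfer matrices. In higher dimensions, Imbrie \cite{Im} proved
level spacing bounds, logarithmic in the spacing, for certain finitely supported laws at
strong disorder. For Bernoulli potentials, Wegner estimates sufficient for localization
near the spectral edge are due to Ding and Smart \cite{DS} in the plane, and to Li, Liu
and Zhang \cite{LLZ} in general dimension. We have not found \eqref{minami} in the
literature for any singular law when $d\ge2$.

\begin{theorem}\label{thm two}
Assume \eqref{holder}. There are $C$ and $\ell$, depending only on $d,M,C_0,\alpha$,
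such that \eqref{minami} holds for every interval $I$ and every finite box $\Omega$
whose sides have at least $\ell$ points.
\end{theorem}

No localization is assumed, and $\alpha$ may be arbitrarily small. The converse is
elementary (see Sec.~\ref{sec final}), so we obtain a characterization.

\begin{corollary}\label{cor iff}
Let $d\ge2$ and let the $\om_x$ have a common compactly supported law $\mu$. Then
\eqref{minami} holds on all sufficiently large cubes if and only if $\mu$ satisfies
\eqref{holder} for some $\alpha>0$.
\end{corollary}

Thm.~\ref{thm two} is the case $n=2$ of the following statement.

\begin{theorem}\label{thm n}
Assume \eqref{holder} and let $n\ge1$. There are $C$ and $\ell$, depending only on
$n,d,M,C_0,\alpha$, such that
$$\E\big[\cN(I)(\cN(I)-1)\cdots(\cN(I)-n+1)\big]\le C\big(|I||\Omega|\big)^n$$
for every interval $I$ and every finite box whose sides have at least $\ell$ points.
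\end{theorem}

The classical proofs average an $n\times n$ minor of $\im(H-z)^{-1}$ over the potentials
at the $n$ sites that index it. For a singular law this average need not be bounded.
It becomes bounded if one also averages over a neighborhood of fixed size. Put
$$\Lambda_L(x)=\{w\in\Omega:\ |w-x|_\infty\le L\}.$$

\begin{theorem}\label{thm local}
Assume \eqref{holder} and let $n\ge1$. There are $C$ and $L$, depending only on
$n,d,M,C_0,\alpha$, with the following property. Let $\Omega$ be a finite or infinite
box whose sides have at least $2L+1$ points, let $x_1,\dots,x_n\in\Omega$ be distinct,
and let $\Lambda=\bigcup_i\Lambda_L(x_i)$. Then, for $\im z>0$ and for every choice of
the values $\om_w\in[-M,M]$, $w\notin\Lambda$,
\begin{equation}\label{local}
\int\det\big[\im(H-z)^{-1}(x_i,x_j)\big]_{i,j=1}^n\ \prod_{w\in\Lambda}d\mu_w(\om_w)\le C .
\end{equation}
\end{theorem}

To prove this, we split each $\mu_w$ into a smooth part and a rough part. An $L^2$
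smoothing estimate for an averaging operator on $SL_2(\R)$ disposes of the terms with
many rough sites. In the remaining terms, unique continuation moves the minor to $n$
smooth sites, where the classical bound applies with a small loss. The H\"older
condition then recovers that loss.

Gaussian integrals and transfer operators were applied to one-dimensional Anderson
models by Campanino and Klein \cite{CK}. The use of an uncertainty principle for
singular laws goes back to Shubin, Vakilian and Wolff \cite{SVW}, and that of expansion
in $SL_2(\R)$ to Bourgain \cite{Bo1}. Our unique continuation lemma takes a union bound
over discretized Cauchy data, as in \cite{DS}.

\section{Examples and applications}

We list some laws to which the theorems apply and two consequences. The proofs are in
Sec.~\ref{sec details}.

\medskip
{\bf Cantor laws and Bernoulli convolutions:} For $0<\theta<1$, let $\mu$ be the law of
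$\sum_{k\ge0}\pm\theta^k$ with independent fair signs. If $\theta<1/2$, then $\mu$ is
singular and satisfies \eqref{holder} with $\alpha=\log2/\log(1/\theta)$. Any other
$\theta$ is covered as well, since $\mu$ has the law with parameter $\theta^p<1/2$ as a
convolution factor. Condition \eqref{holder} persists if the potential is multiplied by
a nonzero coupling constant, or if a bounded deterministic potential is added.

\medskip
{\bf Level spacing:} The estimate of \cite{CGK} bounds the probability of a spacing
below $s$ by $Cs^{2\alpha-1}|\Omega|^2$, which is useful only for $\alpha>1/2$.

\begin{corollary}\label{cor gap}
In the setting of Thm.~\ref{thm two}, the probability that two eigenvalues of $H$,
counted with multiplicity, lie within $s$ of each other is at most $Cs|\Omega|^2$.
\end{corollary}

{\bf Point spectrum:} The criterion of Simon and Wolff \cite{SW} deduces point spectrum
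from information at Lebesgue almost every energy. Its proof uses absolute continuity
of the single-site law, which Thm.~\ref{thm local} allows us to drop.

\begin{corollary}\label{cor sw}
Assume \eqref{holder}, let $\Omega=\Z^d$, and let $I$ be an interval. Suppose that, for
every $x$, Lebesgue almost every $E\in I$ and almost every $\om$,
$$\sup_{\eta>0}\|(H-E-i\eta)^{-1}\one_x\|<\infty .$$
Then almost surely the spectrum of $H$ in $I$ is pure point.
\end{corollary}

\section{Background}

\subsection{Dissipative operators}
Call a bounded operator $B$ on $\ell^2(\Omega)$ \emph{dissipative} if it has the form
$B=B_0-i\gamma$, where $B_0$ is real symmetric and $\gamma$ is multiplication by a
function with $\inf\gamma>0$. The inverse $G=B^{-1}$ is complex symmetric, and
\begin{equation}\label{ward}
\im G=G^*\gamma G>0,\qquad \|\gamma^{1/2}G\gamma^{1/2}\|\le1 .
\end{equation}
For finite $S\subset\Omega$ put $\Phi^S(B)=\det[\im G(x,y)]_{x,y\in S}$, with
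$\Phi^\emptyset=1$. By \eqref{ward}, $0<\Phi^S(B)\le\delta^{-|S|}$ if $\gamma\ge\delta$
on $S$. Let $p_\delta(s)=\pi^{-1}\delta/(s^2+\delta^2)$. Part (iii) of the next lemma is
the inequality of \cite{Mi,GV,BHS}; we need the finer statement (ii).

\begin{lemma}\label{lem concave}
Let $B$ be dissipative, and let $S,\Lambda\subset\Omega$ be finite.

(i) As a function of $s$, $\im s\le0$, one has
$\Phi^S(B+s\one_w)=a+\re(b\zeta)-c|\zeta|^2$, where $\zeta=(B+s\one_w)^{-1}(w,w)$ and
$a,b,c$ are constants with $c\ge0$.

(ii) $\int_{\R^\Lambda}\Phi^S(B+s)\prod_{w\in\Lambda}p_\delta(s_w)\,ds
\le\Phi^S(B-i\delta\one_\Lambda)$.

(iii) $\int_{\R^S}\Phi^S(B+s)\,ds\le\pi^{|S|}$.
\end{lemma}

\begin{proof}
By the Schur complement formula, $(B+s\one_w)^{-1}=G_0+\zeta vv^T$, with $G_0$ and $v$
independent of $s$. Since $vv^T$ has rank one, $\Phi^S$ is affine in each of $\zeta$ and
$\bar\zeta$. Thus it has the stated form for some real $c$. Restrict all matrices to
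$S$, and let $\Gamma=\im B^{-1}$ and $v=v_1+iv_2$. Then $-c$ is the coefficient of $t^2$
in $\det(\Gamma+t(v_1v_2^T+v_2v_1^T))$. The matrix
$\Gamma^{-1/2}(v_1v_2^T+v_2v_1^T)\Gamma^{-1/2}$ has at most one positive and at most one
negative eigenvalue, so $c\ge0$.

As $\zeta$ is bounded and holomorphic in the lower half-plane,
$\int\zeta(s)p_\delta(s)\,ds=\zeta(-i\delta)$. Jensen's inequality, applied one site at
a time, gives (ii). For (iii), take $\Lambda=S$, multiply (ii) by $(\pi\delta)^{|S|}$,
and let $\delta\to\infty$.
\end{proof}

\subsection{The Weil representation and flattening}
Let $q(\phi)=\phi_1^2+\phi_2^2-\phi_3^2-\phi_4^2$ on $\R^4$, with associated bilinear
form $q(\phi,\psi)$. The operator
$$\cF f(\phi)=\pi^{-2}\int_{\R^4}e^{-2iq(\phi,\psi)}f(\psi)\,d\psi$$
is unitary on $L^2(\R^4)$. Write
$$n(h)=\begin{pmatrix}1&h\\0&1\end{pmatrix},\qquad
\bar n(h)=\begin{pmatrix}1&0\\h&1\end{pmatrix},\qquad
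a(s)=\begin{pmatrix}e^s&0\\0&e^{-s}\end{pmatrix}.$$
The Weil representation attached to $q$ is a strongly continuous unitary representation
$U$ of $SL_2(\R)$ on $L^2(\R^4)$ with
$$U(n(h))=e^{ihq},\qquad U(\bar n(h))=\cF e^{-ihq}\cF^{-1},\qquad
U(a(s))f(\phi)=e^{2s}f(e^s\phi);$$
see \cite{HT}. For a finite measure or an integrable function $F$ on the group, $U(F)$
denotes the integral of $U$ against $F$.

Identify $PSL_2(\R)$ with its adjoint image, equipped with the Hilbert--Schmidt
distance. Let $\chi_\delta$ be the $L^1$-normalized indicator of the $\delta$-ball about
the identity, and let $Y^{(r)}$ be the $r$-neighborhood of a set $Y$. We use the
following special case of the flattening lemma of Boutonnet, Ioana and Salehi Golsefidy,
which builds on \cite{BG,BS}.

\begin{theorem}[{\cite[Lemma 4.1]{BIS}}]\label{thm flat}
Given $a,\kappa>0$, there is $b>0$ such that the following holds for every compact
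$\mathcal K\subset PSL_2(\R)$ and all sufficiently small $\delta$. Let $\nu$ be a
symmetric probability measure on $\mathcal K$. Suppose that
$\|\nu*\chi_\delta\|_2\ge\delta^{-a}$, and that
$\nu*\nu(Y^{(r)})\le\delta^{-b}r^\kappa$ for all $r\ge\delta$ and all proper closed
connected subgroups $Y$. Then
$\|\nu*\nu*\chi_\delta\|_2\le\delta^b\|\nu*\chi_\delta\|_2$.
\end{theorem}

\subsection{Volumes of semialgebraic sets}
The volume of the fibers of a semialgebraic family is definable in
$\R_{\mathrm{an},\exp}$ by Comte, Lion and Rolin \cite{CLR}, and this structure is
o-minimal by van den Dries and Miller \cite{DM}. The monotonicity theorem for o-minimal
structures, which is uniform in parameters, therefore gives the following.

\begin{theorem}\label{thm omin}
Let $Y\subset\R\times\R^k\times\R^m$ be semialgebraic, with fibers
$Y_{t,y}\subset\R^m$ of finite volume. There is $N$ such that, for every $y$, the line
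can be partitioned into at most $N$ intervals on each of which
$t\mapsto\operatorname{vol}(Y_{t,y})$ is monotone.
\end{theorem}

\section{Proof of Theorem \ref{thm local}}

Write $z=E+i\eta$. We may assume that $|E|\le M+2d+1$ and $\eta\le1$, since otherwise
$\|(H-z)^{-1}\|\le1$. Call a real signed measure $\sigma$ \emph{admissible} if it is
supported in $[-M-2,M+2]$ and $|\sigma|(I)\lesssim|I|^\alpha$ for all intervals $I$.
Implicit constants may depend on $n,d,M,C_0,\alpha$ and $L$, but not on $z$, $\Omega$,
or the scales $\delta,\rho,R$. We put $\hat\sigma(t)=\int e^{-i\om t}d\sigma(\om)$.

\subsection{A smoothing estimate}

\begin{lemma}\label{lem smooth}
There is $\tau=\tau(\alpha)\in(0,1/2]$ such that, for admissible $\sigma,\sigma'$ and
$R\ge1$,
$$\big\|\one_{\{|q|\ge R\}}\,|\hat\sigma(q)|^{1/2}\,\cF\,|\hat\sigma'(q)|^{1/2}
\big\|_{L^2\to L^2}\lesssim R^{-\tau}.$$
\end{lemma}

\begin{proof}
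\emph{Step 1: averaging against an $L^2$ density gains half a derivative.}
We claim that, for $F$ supported in a fixed compact subset of $SL_2(\R)$,
\begin{equation}\label{half}
\big\||q|^{1/2}U(F)\big\|\lesssim\|F\|_2 .
\end{equation}
Use Iwasawa coordinates $n(h)a(s)k$ and absorb the Haar density into $F$. By
Minkowski's inequality in $k$, it suffices to treat
$v'=\iint F(h,s)U(n(h)a(s))v\,dh\,ds$. Put
$m(t)=\int|\int F(h,s)e^{iht}dh|^2ds$. By Cauchy--Schwarz,
$$|v'(\phi)|^2\le m(q(\phi))\int e^{4s}|v(e^s\phi)|^2ds .$$
Changing variables and using Plancherel's theorem, we get
$$\int|q||v'|^2\le\int|v(\phi)|^2\int|e^{-2s}q(\phi)|\,m(e^{-2s}q(\phi))\,ds\,d\phi
\le\tfrac12\|v\|_2^2\int m\lesssim\|F\|_2^2\|v\|_2^2 .$$
This proves \eqref{half}. It follows that $\|(U(n(h))-1)U(F)\|\lesssim|h|^{1/2}\|F\|_2$,
and likewise for any fixed conjugate of $n(h)$. Three such conjugate subgroups give
coordinates near the identity, so
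\begin{equation}\label{hold}
\|(U(\chi_\delta)-1)U(F)\|\lesssim\delta^{1/2}\|F\|_2 .
\end{equation}
Here $\chi_\delta$ has been lifted to a neighborhood of the identity in $SL_2(\R)$.

\smallskip
\emph{Step 2: flattening.} Put $X=|\hat\sigma(q)|^2$, $X'=\cF|\hat\sigma'(q)|^2\cF^{-1}$
and $A=XX'X\ge0$. The operator $X$ is the integral of $U(n(h))$ against the convolution
of $\sigma$ with its reflection, and similarly for $X'$ and $\bar n(h)$. Hence
$A=U(\beta)$ with $|\beta|\lesssim\nu$, where $\nu$ is the law of
$$g=n(h_1)\bar n(h_2)n(h_3)=
\begin{pmatrix}1+h_1h_2&h_1+h_3+h_1h_2h_3\\h_2&1+h_2h_3\end{pmatrix}$$
and the $h_j$ are independent, with a common symmetric law $\lambda$ of bounded support
satisfying $\lambda(I)\lesssim|I|^\alpha$. The measure $\nu$ is symmetric.

The four entries of $g$ are linearly independent polynomials. So if $\|Z\|\approx1$,
then $\tr(Zg)$ is affine in each $h_j$ and its coefficient vector has norm $\approx1$.
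Substituting a bounded value for one variable reduces this norm by a factor smaller than
$t\le1/2$ only if the value lies in an interval of length $O(t)$. Three substitutions give
\begin{equation}\label{nonconc}
\nu\{g:\ |\tr(Zg)|\le r\}\lesssim r^{\alpha/3}.
\end{equation}
The preimage in $SL_2(\R)$ of a proper closed connected subgroup $Y\subset PSL_2(\R)$ is
conjugate to a group of triangular matrices or of rotations. It therefore lies in a
hyperplane $\{\tr(Zg)=0\}$. Conditioning on all factors but the last, we deduce from
\eqref{nonconc} that $\nu^{*k}(Y^{(r)})\lesssim_k r^{\alpha/3}$ in $PSL_2(\R)$.

Since $\|\chi_\delta\|_2\lesssim\delta^{-3/2}$, a bounded number of applications of
Thm.~\ref{thm flat} gives $k=k(\alpha)$ with
$\|\nu^{*k}*\chi_\delta\|_2\lesssim\delta^{-1/8}$ for all small $\delta$. By positivity
this bound lifts to $SL_2(\R)$, and by symmetry the order of the factors can be reversed.
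Thus $F_\delta=\chi_\delta*\beta^{*k}$ satisfies $\|F_\delta\|_2\lesssim\delta^{-1/8}$.

\smallskip
\emph{Step 3: conclusion.} We have
$\|\chi_\delta*\chi_{\delta^2}-\chi_\delta\|_1\lesssim\delta$. By \eqref{hold},
$$\|U(F_\delta)-U(F_{\delta^2})\|\lesssim
\delta+\|(U(\chi_\delta)-1)U(F_{\delta^2})\|\lesssim\delta^{1/4}.$$
As $U(F_\delta)\to A^k$ strongly, summing along $\delta,\delta^2,\delta^4,\dots$ gives
$\|A^k-U(F_\delta)\|\lesssim\delta^{1/4}$. Take $\delta=1/R$ and use \eqref{half} to get
$\|\one_{\{|q|\ge R\}}A^k\|\lesssim R^{-1/4}$. For unit vectors $v$ we have
$\langle Av,v\rangle\le\langle A^kv,v\rangle^{1/k}$, and therefore
$$\big\|\one_{\{|q|\ge R\}}|\hat\sigma(q)|^2\,\cF\,|\hat\sigma'(q)|\big\|
\lesssim R^{-1/(8k)}.$$
Finally, $\|f\cF f'\|$ is monotone in $|f|$ and $|f'|$, while
$|\hat\sigma|^{1/2}\le\theta+\theta^{-3}|\hat\sigma|^2$ and
$|\hat\sigma'|^{1/2}\le\theta+\theta^{-1}|\hat\sigma'|$ for $0<\theta\le1$. Split each
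multiplier into a part at most $\theta$ and a bounded part dominated by the second term.
The norm in the lemma is then $\lesssim\theta+\theta^{-4}R^{-1/(8k)}$. Take
$\theta=R^{-\tau}$ with $\tau=1/(40k)$.
\end{proof}

\subsection{Terms with many rough sites}
Let $L\ge10$, $S=\{x_1,\dots,x_n\}$ and $\Lambda_i=\Lambda_L(x_i)$. For $0<\delta\le1$ put
$$B_\delta=H-z-i\delta\one_\Lambda,\qquad \Phi_\delta(\om)=\Phi^S(B_\delta)\le\delta^{-n},$$
regarded as functions of $\om\in\R^\Lambda$. Let $\kappa_\rho$ be the uniform probability
measure on $[-\rho,\rho]$, $0<\rho\le1$. An admissible measure is \emph{$\rho$-rough} if
it has the form $\nu-\nu*\kappa_\rho$, where $\nu$ is a positive measure on $[-M-1,M+1]$
of mass at most $1$.

\begin{lemma}\label{lem rough}
Let $\sigma_w$, $w\in\Lambda$, be admissible. Suppose that, for some $i$, at least $k$ of
the $\sigma_w$ with $w\in\Lambda_i$ are $\rho$-rough. Then
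$$\Big|\int\Phi_\delta\prod_{w\in\Lambda}d\sigma_w\Big|\lesssim
\delta^{-n-C_dL^{d-1}}\rho^{\frac\tau2(k-C_dL^{d-1})},$$
where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
Remove the faces of the box $\Lambda_i$ to obtain a box $Q$, and remove the faces of $Q$
to obtain $Q^\circ$. Fix the potential outside $Q$. The Schur complement of $B_\delta$
onto $Q$ is
$$K=H|_Q-z-i\delta-\Sigma .$$
Here $\Sigma$ is symmetric, independent of $\om|_Q$, and supported on
$(Q\setminus Q^\circ)^2$. All neighbors of $Q$ lie in $\Lambda$, so \eqref{ward} gives
$\im\Sigma\ge0$ and $\|\Sigma\|\lesssim\delta^{-1}$. By Hadamard's inequality,
$|\det K|\lesssim\delta^{-|Q\setminus Q^\circ|}$ for $\om|_Q\in[-1,1]^Q$.

For $w\in Q$, the entry $B_\delta^{-1}(w,w)$ is a cofactor of $K$ not involving $\om_w$,
divided by $\det K$. By Lemma \ref{lem concave}(i), $\Phi_\delta|\det K|^2$ is thus a
polynomial in $\om|_Q$ of degree at most $2$ in each variable. Its coefficients are
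$\lesssim\delta^{-n-2|Q\setminus Q^\circ|}$, because its values on $[-1,1]^Q$ are. It
therefore suffices to estimate
$$\mathcal I=\int|\det K|^{-2}\prod_{w\in Q}d\sigma'_w,\qquad
d\sigma_w'=\om^{j_w}d\sigma_w,\quad j_w\in\{0,1,2\}.$$
Writing $\phi_w=(\phi_w',\phi_w'')\in\R^2\times\R^2$, we have the absolutely convergent
Gaussian integral
$$|\det K|^{-2}=\pi^{-2|Q|}\int\exp\Big(-i\sum_{v,w}K_{vw}\,\phi'_v\cdot\phi'_w
+i\sum_{v,w}\overline{K_{vw}}\,\phi''_v\cdot\phi''_w\Big)\prod_{w\in Q}d\phi_w .$$
After integration in $\om$, the integrand is a product of three kinds of factors. Each
site contributes a function of $\phi_w$ of modulus at most $g_w(\phi_w)^2$, where
$$g_w(\phi)=|\widehat{\sigma_w'}(q(\phi))|^{1/2}e^{-\delta|\phi|^2/2}.$$
Each edge $\{v,w\}$ contributes $e^{-2iq(\phi_v,\phi_w)}$. Finally, $\Sigma$ contributes
a factor of modulus at most $1$ that involves only the $\phi_w$ with $w\notin Q^\circ$.
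Freeze these last variables; integrating them at the end costs $O(\delta^{-2})$ each.

Slice $Q^\circ$ into layers $Q_1,\dots,Q_m$ perpendicular to $e_1$. Up to a constant, the
remaining integral is
$$\Big\langle D_1T_1D_2\cdots T_{m-1}D_m\bigotimes_{w\in Q_m}g_w,\
\bigotimes_{w\in Q_1}g_w\Big\rangle,\qquad
T_j=\bigotimes_{w\in Q_j}g_w\cF g_{w+e_1}.$$
The $D_j$ are multiplications by functions of modulus at most $1$. They collect the site
factors divided by $g_w^2$, the edges inside a layer, and the edges to frozen sites.

We have $\|g_w\|_2\lesssim\delta^{-1}$ and $\|g_w\cF g_{w+e_1}\|\lesssim1$. If $\sigma_w$
is $\rho$-rough, then $|\widehat{\sigma_w'}(t)|\lesssim\rho(1+|t|)$, so
$g_w\lesssim\rho^{1/4}$ on $\{|q|\le\rho^{-1/2}\}$. Lemma \ref{lem smooth} with
$R=\rho^{-1/2}$ then gives $\|g_w\cF g_{w+e_1}\|\lesssim\rho^{\tau/2}$. Norms multiply
under tensor products, and all but $O_d(L^{d-1})$ sites of $\Lambda_i$ lie in
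$Q_1\cup\dots\cup Q_{m-1}$. The lemma follows.
\end{proof}

\subsection{Unique continuation off a thin set}

\begin{lemma}\label{lem uc}
Given $\eps\in(0,1)$ and $A,N\ge1$, there is $L_0=L_0(d,\alpha,\eps,A,N)$ such that the
following holds for $L\ge L_0$. Let $x\in\Omega$, $Q=\Lambda_L(x)$, and $T\subset Q$ with
$|T|\le AL^{d-1}$. Let $\sigma_w$, $w\in Q$, be positive admissible measures, and let
$0<\delta\le1$. Then, for all $\om|_Q$ outside a set of $\prod\sigma_w$-measure
$\lesssim\delta^N$, every $u:\Omega\to\R$ satisfies
\begin{equation}\label{uc}
|u(x)|\le\delta^{-\eps}\Big(\max_{Q\setminus T}|u|+\max_Q|(H-E)u|+\delta\max_Q|u|\Big).
\end{equation}
\end{lemma}

\begin{proof}
Take $x=0$. We may assume that $J=\log_2(1/\delta)$ is large in terms of all the other
parameters. Suppose that $u$ violates \eqref{uc}, normalized so that the sum in
parentheses is $1$. Extend $u$ by zero to $\Z^d$, and put
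$$m(w)=\lceil\log_2\max(1,|u(w)|)\rceil\quad(|w|_\infty\le L),\qquad
W(r)=\sum_{|w|_\infty\le r}m(w).$$
Then $m$ is supported in $T$, $m\le J+1$, and $m(0)\ge\eps J$.

\smallskip
\emph{Step 1: $m$ has many drops.} By the assumption on the sides of $\Omega$, each
coordinate axis has a unit vector $e$ with $Le\in\Omega$. Fix one such $e$. The equation
at $y+e$ shows that $|u(y)|\lesssim1+|u(y')|$ for some $y'$ with $|y'-y|_\infty\le2$ and
$y'\cdot e>y\cdot e$. Starting at $0$ and iterating, we find at least $L/5$ sites with
$|w|_\infty\le L/2$ and $m(w)\ge\eps J/2$. Hence
\begin{equation}\label{mass}
W(r)\ge\eps JL/10\qquad(r\ge L/2).
\end{equation}
Let $\theta=L^{-1+1/(2d)}$. Since $W(L)\le(2L+1)^d(J+1)$, while $(1+\theta)^{L/5}$ grows
faster than any power of $L$, for large $L$ there is an integer $r\in[L/2,L-2]$ with
\begin{equation}\label{shell}
\sum_{w\in Z}m(w)\le\theta W(r),\qquad Z=\{r<|w|_\infty\le r+2\}.
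\end{equation}
Let $m'$ be $m$ on $\{|w|_\infty\le r\}$ and zero elsewhere. By the Loomis--Whitney
inequality, the $d$ projections of a finite set $Y$ along the coordinate axes have at
least $d|Y|^{1-1/d}$ points in total. Apply this to the superlevel sets of $m'$, which
have at most $|T|$ points. We find an axis such that, for both unit vectors $e$ on it,
$$\sum_w(m'(w)-m'(w+e))_+\ge|T|^{-1/d}W(r).$$
Now choose the sign of $e$ so that $-Le\in\Omega$. By \eqref{shell},
\begin{equation}\label{drops}
\mathcal D:=\sum_{|w|_\infty\le r}(m(w)-m(w+e))_+
\ge\big(A^{-1/d}L^{-1+1/d}-\theta\big)W(r).
\end{equation}

\emph{Step 2: each drop is unlikely.} Fix $m,r,e$, and fix the integer parts of the
values of $u$ on $Z\cap\Omega$. By \eqref{shell} there are $\lesssim2^{\theta W(r)}$
choices for the latter. Define $\tilde u$ to equal these integers on $Z\cap\Omega$ and to
vanish off $\Omega$. At the remaining sites $w+e\in\Omega$, $|w+e|_\infty\le r$, define it
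recursively by
$$\tilde u(w+e)=(E-\om_w)\tilde u(w)-\sum_{v\sim w,\ v\ne w+e}\tilde u(v).$$
Our choice of sign ensures that $w\in\Omega$ here, so $u$ obeys the same recursion with
errors at most $1$. Hence $|u-\tilde u|\lesssim1$. Moreover, $\tilde u(w)$ depends only on
the fixed data and on the $\om_v$ with $v\cdot e<w\cdot e$.

If $|w|_\infty\le r$ and $m(w)>0$, then $|\tilde u(w)|\ge2^{m(w)-1}-O(1)$, and the
equation for $u$ at $w$ gives
$$\Big|(\om_w-E)\tilde u(w)+\sum_{v\sim w,\ v\ne w+e}\tilde u(v)\Big|\lesssim2^{m(w+e)}.$$
Given the potential on the earlier layers, these conditions confine $\om_w$ to a set of
$\sigma_w$-measure $\lesssim2^{-\alpha(m(w)-m(w+e))_+}$. (This is trivial when $m(w)$ is
bounded.) Integrating layer by layer, the configurations compatible with the fixed data
have measure $\lesssim2^{-\alpha\mathcal D}$.

For large $L$, \eqref{mass} and \eqref{drops} give
$$\alpha\mathcal D-\theta W(r)\ge\tfrac1{20}\alpha\eps A^{-1/d}L^{1/d}J\ge(N+1)J .$$
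The number of triples $(m,r,e)$ is polynomial in $J$, so the union bound completes the
proof.
\end{proof}

\subsection{Comparison of consecutive scales}
Fix $\eps=\alpha/(12n)$. Next choose $A\ge1$ so large that
\begin{equation}\label{choiceA}
-n-C_dL^{d-1}+\tfrac12\eps\tau\big((A-C_d)L^{d-1}-1\big)\ge1\qquad\text{for all }L\ge1 .
\end{equation}
Then fix $L\ge10$ as in Lemma \ref{lem uc}, with $N=n+1$. Put
$F(\delta)=\int\Phi_\delta\prod_{w\in\Lambda}d\mu_w$. We will prove that
\begin{equation}\label{step}
F(\delta)\le F(2\delta)+C\delta^{\alpha/4},\qquad0<\delta\le1/2 .
\end{equation}
This implies the theorem: $F(1)\le1$, the errors are summable over dyadic $\delta$, and
$F(\delta)$ tends to the left side of \eqref{local} as $\delta\to0$.

Let $\mu_w^\delta=\mu_w*(p_\delta\one_{[-1,1]})$. By Lemma \ref{lem concave}(ii) and
positivity, $\int\Phi_\delta\prod d\mu_w^\delta\le F(2\delta)$. Replace $\mu_w$ by
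$\mu_w^\delta$ one site at a time. It then suffices to bound
$|\int\Phi_\delta\prod d\nu_w|$ by $C\delta^{\alpha/4}$ when
$\nu_{w_0}=\mu_{w_0}-\mu_{w_0}^\delta$ at one site $w_0$, and
$\nu_w\in\{\mu_w,\mu_w^\delta\}$ at the others. By \eqref{holder},
\begin{equation}\label{cdf}
\sup_t\big|\nu_{w_0}((-\infty,t])\big|\lesssim
\int\min(1,|s|^\alpha)p_\delta(s)\,ds\lesssim\delta^{\alpha/2}.
\end{equation}

Set $\rho=\delta^\eps$. For $w\ne w_0$ write
$\nu_w=\nu_w*\kappa_\rho+(\nu_w-\nu_w*\kappa_\rho)$, and expand the product. This gives a
bounded number of products $\prod\sigma_w$ of admissible measures. Fix one, and let $T$
consist of $w_0$ and the sites at which the rough summand was chosen. If
$|T\cap\Lambda_i|>AL^{d-1}$ for some $i$, the corresponding integral is $O(\delta)$ by
Lemma \ref{lem rough} and \eqref{choiceA}.

Assume therefore that $|T\cap\Lambda_i|\le AL^{d-1}$ for every $i$. Call $\om$ \emph{good}
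if, for each $i$, \eqref{uc} holds with $x_i$ and $T\cap\Lambda_i$ for all $u$. By
Lemma \ref{lem uc}, the other configurations have $\prod|\sigma_w|$-measure
$\lesssim\delta^{n+1}$. We claim that, for good $\om$,
\begin{equation}\label{move}
\Phi_\delta(\om)\lesssim\rho^{-2n}\sum_{S'\subset\Lambda\setminus T,\ |S'|\le n}
\Phi^{S'}(B_\delta).
\end{equation}
Let $\gamma=\eta+\delta\one_\Lambda$ and $V_w=\gamma^{1/2}B_\delta^{-1}\one_w$. By
\eqref{ward}, $\Phi^{S'}(B_\delta)=\|\bigwedge_{w\in S'}V_w\|^2$ and
$\|V_w\|\le\gamma(w)^{-1/2}$. For $w\in\Lambda$, the vectors
$$\delta V_w\qquad\text{and}\qquad
\sum_v(H-E)(w,v)V_v=\gamma(w)^{1/2}\one_w+i\gamma(w)V_w$$
thus have norm at most $3$. By finite-dimensional duality, \eqref{uc} expresses the
functional $u\mapsto u(x_i)$ as a linear combination of the functionals on its right
side, with coefficients $O(\rho^{-1})$. Apply this linear identity to $w\mapsto V_w$. It
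writes $V_{x_i}$ as a combination, with coefficients $O(\rho^{-1})$, of the $V_w$ with
$w\in\Lambda\setminus T$ and of boundedly many vectors of norm at most $3$. Expanding
$V_{x_1}\wedge\dots\wedge V_{x_n}$ proves \eqref{move}.

Now average over the smooth sites:
$$f(\om)=\int\Phi_\delta(\om+s)\prod_{w\in\Lambda\setminus T}d\kappa_\rho(s_w).$$
The integral to be estimated is $\int f\,d\varsigma$, where
$\varsigma=\prod_{w\in T}\sigma_w\times\prod_{w\in\Lambda\setminus T}\nu_w$. By
Lemma \ref{lem concave}(iii), each $\Phi^{S'}$ in \eqref{move} has average
$\lesssim\rho^{-n}$. Consequently, for a suitable constant $C_1$,
$$f(\om)\le C_1\rho^{-3n}+\delta^{-n}\,
\kappa_\rho^{\otimes(\Lambda\setminus T)}\{s:\ \om+s\text{ is not good}\}.$$
The truncation $f_1=\min(f,C_1\rho^{-3n})$ therefore satisfies
\begin{equation}\label{trunc}
\int(f-f_1)\,d|\varsigma|\lesssim\delta^{-n}\delta^{n+1}=\delta .
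\end{equation}

It remains to treat $f_1$. The compression of $B_\delta^{-1}$ to $\Lambda$ is
$(\om+K_0)^{-1}$, where $K_0$ is a symmetric $|\Lambda|\times|\Lambda|$ matrix,
independent of $\om|_\Lambda$, with $\im K_0<0$. Thus $f(\om)$ is the volume under the
graph of a rational function over a cube. These regions form a semialgebraic family with
parameters $\om,K_0,\rho$, and only finitely many families occur for the given $n,d,L$.
By Thm.~\ref{thm omin}, $f$ has a bounded number of intervals of monotonicity as a
function of $\om_{w_0}$, uniformly in all other parameters. So $f_1$ has total variation
$\lesssim\rho^{-3n}$ in $\om_{w_0}$. Integrating by parts in that variable and using
\eqref{cdf}, we obtain
$$\Big|\int f_1\,d\varsigma\Big|\lesssim\rho^{-3n}\delta^{\alpha/2}=\delta^{\alpha/4}.$$
Together with \eqref{trunc}, this proves \eqref{step} and the theorem. \qed

\section{Details of the counting estimates and corollaries}\label{sec details}

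\subsection{Eigenvalue counting (Thms.~\ref{thm two}, \ref{thm n} and Cor.~\ref{cor gap})}
Let $I=[E-\eta,E+\eta]$ and $z=E+i\eta$. The positive matrix $2\eta\im(H-z)^{-1}$ has at
least $\cN(I)$ eigenvalues that are $\ge1$. The $n$-th elementary symmetric function of
its eigenvalues is the sum of its principal $n\times n$ minors, so
$$\binom{\cN(I)}n\le|I|^n\sum_{S\subset\Omega,\ |S|=n}\Phi^S(H-z).$$
Taking expectations and applying Thm.~\ref{thm local} gives Thm.~\ref{thm n}, and hence
Thm.~\ref{thm two}. For Cor.~\ref{cor gap}, let $s\le1$ and apply \eqref{minami} to the
$O(1/s)$ intervals $[js,(j+2)s]$, $j\in\Z$, that meet $[-M-2d,M+2d]$.

\subsection{Point spectrum (Cor.~\ref{cor sw})}
Fix $x$, take $\Lambda=\Lambda_L(x)$ from Thm.~\ref{thm local} with $n=1$, and let $P$ be
the projection onto $\ell^2(\Lambda)$. By Fubini's theorem, almost every configuration
outside $\Lambda$ has an extension, with operator $H_0$, for which
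$$Z=\Big\{E\in I:\ \sup_{\eta>0}\|(H_0-E-i\eta)^{-1}P\|=\infty\Big\}$$
is Lebesgue null. Fix such an outside configuration. By \eqref{local}, the spectral
measure of $\one_x$ for $H$, averaged over $\om|_\Lambda$, has a bounded density. So for
almost every $\om|_\Lambda$ this spectral measure does not charge $Z$.

It remains to show that, for every $\om|_\Lambda$, the measure
$\sigma(\cdot)=\tr P\one_{(\cdot)}(H)P$ is pure point on $I\setminus Z$. Let
$G=(H-E-i\eta)^{-1}$ and $h=\tr PGP$. For $E\in I\setminus Z$, the resolvent identity gives
\begin{equation}\label{swb}
\im h=\eta\|GP\|_{HS}^2\le C_E\,\eta\,(1+\|PGP\|^2).
\end{equation}
For Lebesgue almost every $E$ the right side tends to $0$ with $\eta$, so $\sigma$ has no
absolutely continuous part in $I$. For almost every $E$ with respect to the singular part
of $\sigma$, we have $|h|\to\infty$, and $PGP/h$ converges by Poltoratski's theorem
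\cite{Po}. At such $E\in I\setminus Z$, \eqref{swb} gives $\im(-1/h)=O(\eta)$. The
Schwarz--Pick inequality then bounds the derivative of $-1/h$ on the vertical segment
above $E$, so that $1/h=O(\eta)$. Hence $\sigma(\{E\})=\lim\eta|h|>0$. Since $x$ was
arbitrary, the corollary follows.

\section{Final comment}\label{sec final}

Neither condition in \eqref{holder} can be omitted. Let $d\ge2$, let $\Omega$ be a cube of
side at least $2$, and let the $\om_x$ have a common law $\mu$. By the symmetry of the
coordinates, the operator with $\om=0$ has a multiple eigenvalue $E_0$. If every $\om_x$
lies in a closed interval $I$, then $\cN(E_0+I)\ge2$. So \eqref{minami} forces
$\mu(I)^{|\Omega|}\le C(|I||\Omega|)^2$, and $\mu$ is H\"older. This completes the proof
of Cor.~\ref{cor iff}. For laws with atoms, an estimate such as \eqref{minami} can hold
only with an additive error or a lower bound on $|I|$, and our argument does not address
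that case.

As for the support, let $\mu$ be the average of a Cantor law of dimension $\alpha$, with
$\mu([0,r])\gtrsim r^\alpha$, and the law with density $\beta t^{-1-\beta}$ on
$[1,\infty)$. With probability $\gtrsim r^{\alpha+2d\beta}$ we have $|\om_x|\le r$ and
$\om_y\ge1/r$ for all $y\sim x$. The function $u=\one_x-\sum_{y\sim x}\om_y^{-1}\one_y$
then satisfies $\|Hu\|\lesssim r$. Using two distant sites, we find that
$\cN([-Cr,Cr])\ge2$ with probability $\gtrsim r^{2(\alpha+2d\beta)}$. Thus \eqref{minami}
fails for this H\"older law whenever $\alpha+2d\beta<1$.

\end{document}
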